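\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{tikz}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\def\Z{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\p{{\mathfrak p}}

\title{Jones polynomials of quasipositive knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We show that the Jones polynomial of any knot is also the
Jones polynomial of a quasipositive knot. That knot can be chosen to bound an
exact Lagrangian surface of any sufficiently large genus. Thus the Jones
polynomial gives no obstruction to quasipositivity, and there are
quasipositive knots of every slice genus whose Jones polynomial is trivial.
\end{abstract}

\maketitle

A knot is quasipositive if it closes a braid that can be written using only
conjugates of the positive Artin generators. It is fillable if one of its
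Legendrian representatives bounds an orientable exact Lagrangian surface. Such
a surface realizes the smooth slice genus (\cite{Ch}). By results of
Y.~Eliashberg and of M.~Boileau and S.~Orevkov, fillable knots are
quasipositive (\cite{BO}, see~\cite{HS}). The HOMFLY polynomial often shows
that a knot is not quasipositive, through H.~Morton's inequality (\cite{Mo}).
We prove that the Jones polynomial $V$ never does.

\begin{theorem} Let $K$ be a knot and let $g$ be an integer not smaller than
the genus of $K$. Then there is a fillable, hence quasipositive, knot
$\widetilde K$ of slice genus $g$ with $V_{\widetilde K}=V_K$.
\end{theorem}

L.~Rudolph realized all Alexander polynomials by quasipositive knots
(\cite{Ru}). S.~Baader did the same for Vassiliev invariants of bounded order
(\cite{Ba}), which realizes $V_K$ modulo any power of $t-1$. Bounds on the
degree of the Jones polynomial of a quasipositive knot were conjectured by
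T.~Fiedler and refuted by A.~Stoimenow (\cite{St}).

For the trivial knot $K$, theorem~1 gives non-slice knots with $V=1$. Links
with the Jones polynomial of an unlink were found in~\cite{EKT}, and knots with
$V\equiv 1$ modulo powers of two in~\cite{EF}. We know of no non-trivial knot
with $V=1$ in the literature. Our result is incompatible with the claim, made
in a version of the preprint~\cite{CC}, that no such knot exists.

The proof constructs a fillable tangle which the Jones polynomial cannot tell
from a negative twist of a band. We tie knots into bands, as in~\cite{BF}, and
use Brunnian modifications in the spirit of K.~Habiro's claspers (\cite{Ha}).
At roots of unity we correct errors order by order, with local moves available
in both signs, as in~\cite{Oh} and~\cite{Ba}. The new ingredient is a tangle
that adds polynomials; it makes the corrections exact.

Put $\Lambda=\Z[t^{\pm1}]$, $Q=t+2+t^{-1}$ and $\omega=e^{2\pi i/3}$. Let $F$
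be an orientable surface made of discs and bands. In the Kauffman bracket of
$\partial F$, each band is the sum of the second Jones--Wenzl projector (the
band is \emph{active}) and a multiple of the cut band (the band is
\emph{idle}). Hence
$$V_{\partial F}=(-t^{1/2}-t^{-1/2})^{\chi(F)-1}\sum_G\langle G\rangle .$$
Here $G$ runs through the subgraphs of the spine of $F$ that contain all
vertices. The term $\langle G\rangle$ is the Yamada polynomial, normalized to
be the flow polynomial in $Q$ on plane graphs (\cite{Ya}, \cite{FK}). We use
the following rules.

\begin{enumerate}
\item A half twist in an edge gives a factor $(-t)^{\pm1}$. A positive full
twist, that is one with two positive crossings in $\partial F$, gives $t^2$.
Tying a knot $C$ with zero framing gives $J_C$, its normalized coloured Jones
polynomial of dimension three.

\item A part of a graph which leaves a ball by one edge vanishes. If it leaves
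by two or three edges, it is a $\Lambda$-multiple of an edge or of a trivalent
vertex. In a plane graph, a trivalent vertex joined to another vertex by two
edges can be merged into it, with a factor $Q-2$. A triangle of trivalent
vertices can be contracted, with a factor $Q-3$.

\item Let $1$, $E$, $X$ denote two parallel edges, a cup and a cap, and a
four-valent vertex. One of the two crossings equals $R=t+t^{-1}E-X$. It has the
eigenvalues $t^{-2}$, $-t^{-1}$, $t$ on the projectors $E/(Q-1)$,
$(X-E)/(Q-2)$ and their complement. So $R^n=t^n+\beta_nX+(\sigma_n-\beta_n)E$,
where
$$\beta_n=\frac{(-t)^{-n}-t^n}{Q-2},\qquad
\sigma_n=\frac{t^{-2n}-t^n}{Q-1}.$$

\item We call $R^{2N}$ an \emph{$N$-fold clasp}. Suppose a loop at the end of a
stem clasps an edge $N$ times. By (2) and (3) we may join the stem directly to
that edge, with a factor
$$c_N=\sigma_{2N}+(Q-3)\beta_{2N}.$$
We have $c_1=-\kappa Q$, where $\kappa=(1-t^{-1})(Q-3)$.
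\end{enumerate}

Powers of $-t$ that can be removed by half twists will be suppressed.

A \emph{piece} is a tangle which can replace a segment of a band, joins the
same end points, and becomes a trivial knot when both ends are capped. It leaves
the idle term unchanged and multiplies the active term by an element of
$\Lambda$, its \emph{value}. We often denote a piece by its value. A band with
a free end can be retracted through any piece.

A \emph{finger} is a band with a free end. To put a \emph{lock} on a finger,
attach two bands to its end so as to form a standard punctured torus, and give
each of them a \emph{trigger}. A trigger is either an $N$-fold clasp with some
other band, its \emph{target}, or a piece $y\equiv1 \bmod (t+1)$. If one trigger
is removed, the punctured torus compresses, and the lock can be erased by an
isotopy of the boundary. This happens when a target is cut or retracted.

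Apart from locks, our surfaces in balls will be unions of trees. The
\emph{value} of such a surface is $\sum_G\langle G\rangle$, divided by $Q$ for
each lock. It depends only on the boundary tangle, and ignores split trivial
components.

By inclusion and exclusion, a lock contributes two terms. The first is that of
a free end. The second is $Q^{-1}$ times the term in which both bands of the
lock are active and each trigger is replaced by $R^{2N}-1$ or $y-1$. These
differences are divisible by $t+1$, so all coefficients lie in $\Lambda$. If
the finger is active, only the second term survives, and the targets must be
active.

Suppose the finger is active and the triggers are a simple clasp and a piece
$y$. The second band is a loop which crosses the first one once. By (3) it can
be deleted with the factor $(Q-2)(Q-1)-(Q^2-3Q+3)=-1$. So by (4) the lock acts
as a vertex joining the finger to its target, multiplied by $\kappa(y-1)$.

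A \emph{lasso} is a finger with a lock of this last kind, whose target is the
finger itself, and whose resulting loop clasps another band $N$ times. Cutting
the finger leaves a split trivial knot and a stub that retracts. Therefore a
lasso can be erased once the band it encircles is retracted: it is then a
trivial connected summand. An idle lasso contributes $1$. An active one acts as
a vertex on the encircled band, multiplied by $\kappa(y-1)c_N$. If we base the
lasso on the band it encircles, we obtain a piece of value
$$L_N(y)=1+\kappa c_N(Q-2)(y-1).$$

We turn to fillings. Exact Lagrangian cobordisms arise from Legendrian
isotopies, from births of standard trivial knots, and from oriented surgeries
along Legendrian arcs (\cite{Ch}, \cite{EHK}; see \cite{HS}, theorem~2.2). A
surgery attaches the band formed by two vertical translates of the front of the
arc. Stabilizing the arc adds a positive full twist. Hence any band that
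respects orientations is realized by a surgery, once it has been given enough
positive full twists (compare~\cite{EL}). Indeed, we create suitably oriented
cusps at its feet by Reidemeister moves, approximate its core by a Legendrian
arc, and stabilize.

Call a piece \emph{admissible} if it can be obtained from two facing cusps in a
small box by isotopies, births, and one more surgery than births. Let
$\A\subset\Lambda$ be the set of values of admissible pieces.

\begin{enumerate}
\setcounter{enumi}{4}
\item The set $\A$ is closed under products: place a birth between two pieces.
It contains $1$ and $t^2$. It contains $t^{-4}J_C$ for each Legendrian knot $C$
with $tb(C)=1$, since tying $C$ into an arc raises its framing by two. For the
positive trefoil this value is
$$\tau=t^{-2}+t-t^3+t^4-t^5-t^6+t^7.$$

\item Consider an operation on pieces which adds a split trivial knot and joins
it by a band, the \emph{root}, that avoids a ball around the old piece. Then
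there is a number $k_0$ with this property: if the operation changes $y\in\A$
into $y+\lambda$, then
$$y+(-t)^k\tau^j\lambda\in\A\qquad(k\geqslant k_0,\ j\geqslant0).$$
To see this, realize the twisted root by a Legendrian arc for the trivial
piece, once for each parity of $k$. Shrink the old piece into a ball that the
arc avoids, and tie $j$ trefoils into the arc. The factors $(-t)^k\tau^j$
generate $\Lambda$ as an additive group, because $t^{-2}\in\Z[t,\tau]$.
\end{enumerate}

The last tool is a statement about polynomials.

\begin{lemma} Let $\mu_i=p_i/q_i$ for $0\leqslant i\leqslant s$, where
$p_i,q_i\in\Lambda\setminus\{0\}$ and $p_0=1$. Assume that at each point of the
unit circle $|p_i|>|q_i|$ for some $i$. Let $B_1,B_2,\ldots$ be sets of
rational functions, such that $B_1$ contains $0$ and all $\pm t^k$, and
$B_{h+1}\supset\mu_iB_h+\mu_jB_h$ for all $h,i,j$. Then every finite subset of
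$\Lambda$ is contained in some $B_h$.
\end{lemma}

\begin{proof} Write $\|f\|_\infty$ and $\|f\|_1$ for the maximum and the sum of
the absolute values of the coefficients of $f$. Fix $\rho\geqslant2$. Take a
smooth partition of unity $(\chi_i)$ on the circle, invariant under conjugation
and subordinate to the sets $\{|p_i|>|q_i|\}$. As $m\to\infty$, the functions
$\chi_i(q_i/p_i)^m$ tend to zero in $C^1$, hence in $\|\cdot\|_1$. Fix a large
$m$ and truncate the Fourier series of $\chi_i/p_i^m$. This gives real Laurent
polynomials $u_i$ with
$$\|q_i^mu_i\|_1\leqslant1/\rho,\qquad
\Big\|q_0^m\Big(1-\sum p_i^mu_i\Big)\Big\|_1\leqslant1/\rho .$$
For $f\in\Lambda$, let $f_i$ be $u_if$ with its coefficients rounded to
integers. Then
$$f=\sum\mu_i^m\cdot q_i^mf_i+\mu_0^m\cdot q_0^m\Big(f-\sum p_i^mf_i\Big).$$
This expresses $f$ through $s+2$ polynomials whose coefficients are at most
$\|f\|_\infty/\rho+O(1)$. Their spans exceed that of $f$ by $O(1)$.

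Apply this to $q_0^ef$ and iterate $l=\lceil e\log\|q_0\|_1/\log\rho\rceil$
times. We reach $(s+2)^l$ polynomials of span $O(e)$ with bounded coefficients.
If $\rho$ was chosen large enough, then $(s+2)^l=O(2^{e/2})$. So for all large
$e$, the polynomial $q_0^ef$ is a sum of at most $2^e$ terms
$\pm t^k\mu_{i_1}\cdots\mu_{i_{ml}}$. Each term lies in $B_{ml+1}$. Adding them
in pairs, $e$ times over and with the multiplier $\mu_0$, gives
$f\in B_{ml+e+1}$.
\end{proof}

\begin{proof}[Proof of theorem~1]
It suffices to show that $t^{-2}\in\A$. Indeed, present a Seifert surface of
genus $g$ for $K$ as a disc with $2g$ bands. Starting with the standard
Legendrian trivial knot, attach these bands by surgeries, the $i$-th one with
$m_i\geqslant0$ extra positive twists. Then insert into the $i$-th band an
admissible piece of value $t^{-2m_i}$. The resulting knot $\widetilde K$ has a
filling of genus $g$ and the same Jones polynomial as $K$.

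\medskip
The first step is a tangle that adds. A \emph{cell} is a surface in a ball with
three band ends on the boundary, called \emph{entrance}, \emph{exit} and
\emph{side}. Apart from locks it consists of two trees, one containing entrance
and exit, the other containing the side. We require that capping the exit turns
the boundary tangle into two trivial caps. By (2), the value of a cell is
$$1+Z\,(\text{edge entrance--exit})+Y\,(\text{vertex})
+Y^*\,(\text{edge side--exit}).$$
For example, take a straight band, and a lasso with trigger $y$ that comes from
the side and clasps the band once. This is the \emph{basic cell} of $y$. It has
$Z=1$ and $Y=\kappa c_1(y-1)$.

\begin{figure}[ht]
\begin{tikzpicture}[scale=0.95,thick,>=stealth]
\draw (0,0) node[left]{entrance} -- (10,0) node[right]{exit};
\node[below] at (5.5,0) {$a$};
\fill (1,0) circle (2.5pt) node[below]{$D_1$};
\fill (3,0) circle (2.5pt) node[below]{$D_2$};
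\fill (5,0.8) circle (2.5pt) node[right]{$D_3$};
\draw[->,rounded corners] (3,0) -- (3,2.5) -- (7.5,2.5) -- (7.5,0.08);
\node[left] at (3,2) {$P_0$};
\node[above] at (5,2.5) {$P_1$};
\node[right] at (7.5,1.5) {$P_2$};
\draw[->,rounded corners] (3,0) -- (2.1,0.7) -- (2.92,1.3);
\node at (1.9,0.7) {$U$};
\draw (3,0) -- (5,0.8);
\node at (3.7,0.55) {$b$};
\draw (5,0.8) -- (4,2.5);
\draw (5,0.8) -- (6,2.5);
\node at (4.7,1.85) {$S_1$};
\node at (5.9,1.6) {$S_2$};
\draw[->,rounded corners] (5,0.8) -- (3.9,1.1) -- (4.42,1.6);
\node at (3.7,1.2) {$S$};
\node[draw,fill=white] at (4,2.5) {$T_1$};
\node[draw,fill=white] at (6,2.5) {$T_2$};
\draw[->,rounded corners] (1,0) -- (1,3.4) -- (9,3.4) -- (9,0.08);
\node[left] at (1,2) {$H$};
\draw[->] (5,4.2) node[above]{side} -- (5,3.48);
\end{tikzpicture}
\caption{}
\end{figure}

From two cells $T_1$, $T_2$ we form the \emph{gate} of figure~1, in which lines
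stand for bands and dots for discs. The finger $P$ runs through $T_1$ and
$T_2$, each time from entrance to exit, and has the segments $P_0,P_1,P_2$. The
bands $S_1,S_2$ lead to the sides of the cells. The band from $D_2$ to the exit
is called $a$. Four fingers carry locks whose triggers are both clasps:
$$\begin{array}{l|cccc}
\text{finger} & P & U & S & H\\ \hline
\text{first target} & a & P_0 & S_1 & a\\
\text{second target} & U & b & S_2 & S
\end{array}$$
The first clasp is simple and sits at the arrowhead. The second band of each
lock is drawn out as a thin loop, above the rest of the diagram, to its target.
It clasps that target once, twice or three times; these four \emph{clasp
numbers} will be chosen later. Finally, a lasso comes from the side and clasps
$H$ exactly $N$ times.

Suppose that the lock of $P$ is erased. Then $P_2$ retracts, the cells $T_2$
and $T_1$ turn into caps, and $P_0,S_1,S_2$ retract. After that $U$, $S$, $b$,
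$H$ and the lasso disappear in turn. Capping the exit retracts $a$ and starts
this process. So the gate is a cell.

Cutting any non-empty set of segments $P_j$ also starts it. The first of the
cuts frees $P_0$, which erases the lock of $U$ and then that of $P$. What
remains is a straight band, a cap, and split trivial knots. By inclusion and
exclusion, the states in which some $P_j$ is idle add up to the value of a
straight band.

In the other states, $T_i$ contributes $Z_i$ if $S_i$ is idle, and $Y_i$ if
$S_i$ is active. If both $S_1$ and $S_2$ are idle, then $S$ and $b$ retract and
the locks of $U$ and $P$ can be erased. The active band $P$ then has a free end,
so these states add up to zero. If exactly one of them is idle, then $S$, $H$
and the lasso disappear. The remaining diagram is the same in both cases. It
equals an edge times some $\delta\in\Lambda$, which depends only on the clasp
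numbers of $P$ and $U$.

It remains to choose the trigger of the lasso. Let $n$ be even. Omit $T_2$,
$S_2$, $S$, $H$ and the lasso from the gate, and let $T_1$ be the basic cell of
the twist $t^{\pm n}$. This gives a piece of value
$$W^\pm=1+\delta\kappa c_1(t^{\pm n}-1).$$
We use $W^\pm$ as the trigger. It has no effect when the lasso is idle, and
$W^--1=-t^{-n}(W^+-1)$. After twisting the lasso, we therefore have two gates
with
\begin{equation}\tag{$*$}
\begin{gathered}
Z=1+\delta(Z_1Y_2+Y_1Z_2)+\gamma Y_1Y_2,\\
Y=\pm\alpha Y_1Y_2,\qquad Y^*=\pm\alpha^*Y_1Y_2 .
\end{gathered}
\end{equation}
The constants $\alpha,\alpha^*,\gamma\in\Lambda$ depend neither on the cells
nor on the sign, and $\alpha$ is divisible by $\delta(t^n-1)c_N$.

\medskip
The second step is the choice of the parameters. Fix a prime ideal
$\p\subset\Lambda$ of height one which either contains no cyclotomic polynomial
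or equals $\p_3=(t^2+t+1)$. None of $\kappa$, $c_1$, $Q-2$, $Q-3$ lies in $\p$.

There is a multiple $M$ of $12$ with the following property: for each $\zeta$
on the unit circle with $\zeta^M\neq1$, some piece $y\notin\p$ satisfies
$|y(\zeta)|<1$. For this, consider the twisted lasso pieces
$$y=1+(-t)^k\ell,\qquad \ell=L_1(t^m)-1=\kappa c_1(Q-2)(t^m-1),$$
with $m$ even. If the order of $\zeta$ is large or infinite, we can choose $m$
with $0<|\ell(\zeta)|<1$. For infinitely many $k$, the argument of
$(-\zeta)^k\ell(\zeta)$ is then within $\pi/3$ of $\pi$, so that
$|y(\zeta)|<1$. If $\p\neq\p_3$, at most one $k$ gives $y\in\p$. No $k$ gives
$y\in\p_3$, since $y(\omega)\equiv1\bmod(1-\omega)$.

We take $(n,N)=(M,1)$ if $\p\neq\p_3$, and $(n,N)=(4,M)$ if $\p=\p_3$. By (3)
and (4), $c_M$ vanishes at all $M$-th roots of unity except those of orders $3$
and $4$, and $c_M(\omega)\neq0$. So $(t^n-1)c_N\notin\p$. Moreover, the
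polynomial $q=\alpha/\delta$ vanishes at all $M$-th roots of unity, with the
possible exception of $\omega^{\pm1}$ when $\p=\p_3$.

Now we choose the clasp numbers. By the cubic relation for $R^2$, the identity
multiplied by $(1-t^2)(1-t^{-2})(1-t^{-4})\notin\p$ is a $\Lambda$-linear
combination of $R^2-1$, $R^4-1$ and $R^6-1$. The constant $\delta$ is linear in
each of the second clasp differences of $P$ and $U$. Replace both by the
identity. The thin loops then shrink, and each of the two locks acts as
$\kappa$ times a vertex on its first target. We are left with a plane graph,
and (2) gives $\kappa^2(Q-2)^3\notin\p$. So $\delta\notin\p$ for some clasp
numbers of $P$ and $U$, which we fix.

Next make the same replacement for $S$ and $H$ in $\alpha$ and $\alpha^*$. The
part formed by $D_3$, $S$, $S_1$, $S_2$ and the vertices at $T_1$, $T_2$
contracts to one vertex, with the factor $\kappa(Q-2)(Q-3)$. Everything below
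$H$ then becomes $\delta$ times an edge. Thus $\alpha$ and $\alpha^*$ turn into
$$\kappa^3c_N(W^+-1)\,\delta\,(Q-2)(Q-3),$$
multiplied by $Q-3$ and by $Q-2$, respectively. Neither product lies in $\p$.
So one choice of the clasp numbers of $S$ and $H$ gives $\alpha\notin\p$; we
call the result the \emph{ordinary} gate. Another choice, possibly the same,
gives $\alpha^*\notin\p$; we call the result the \emph{final} gate.

\medskip
The third step produces an element $\lambda\notin\p$ with
$\A+\lambda\Lambda\subset\A$.

A cell remains a cell if we put half twists or pieces into its ends. A factor
put into the exit multiplies $Z$ and $Y$, while a factor put into the side
multiplies only $Y$. We may also tie the three ends together like the edges of
a theta-curve. We use the closure of $R^7$, with a short arc between its two
strands. This multiplies $Y$ by
$$\Theta=\sigma_7+(Q-3)\beta_7.$$
It leaves $Z$ unchanged if entrance and exit form an unknotted cycle. After a
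cyclic rotation of the ends they form the torus knot, and $Z$ is multiplied by
$$\Gamma=(Q-1)(t^7+\beta_7)+\sigma_7-\beta_7.$$
At $t=\omega$ we have $Q=1$, $\beta_7=-1$ and $\sigma_7=7(\omega^2-1)$. Hence
$$|\Theta(\omega)|^2=|7\omega^2-5|^2=109,\qquad
|\Gamma(\omega)|^2=|7\omega^2-6|^2=127.$$

Let $q$ refer to the ordinary gate, and put $q_0=q\Theta^r$. Here $r=0$ if
$\p\neq\p_3$; otherwise $r$ is so large that
$|q_0(\omega)|<|\Gamma(\omega)|^r$. The open set on which $|q_0|<1$ or
$|q_0|<|\Gamma|^r$ contains all $M$-th roots of unity. By the second step and
compactness, and after taking powers, there are pieces
$y_1,\ldots,y_{s-1}\notin\p$ such that at every other point of the circle
$|q_0y_i|<1$ for some $i$.

We \emph{dress} a cell by tying $r$ theta-curves in the unknotted position and
putting all $y_i$ into the exit. As variants, we move one $y_i$ to the side, or
we rotate the theta-curves. All these dressings multiply $Y$ by
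$\Delta=\Theta^r\prod y_i\notin\p$. They multiply $Z$ by $q\Delta\mu_i$, where
$$\mu_0=1/q_0,\qquad \mu_i=1/(q_0y_i)\quad(0<i<s),\qquad \mu_s=\Gamma^r/q_0 .$$
These multipliers satisfy the assumption of lemma~1.

We now define cells of depth $h$, all with $Y=\pm v_h$. The basic cell of $W^+$
has $Y=v_0=\kappa c_1(W^+-1)$, which is divisible by $\delta(1+t)$. Opposite
half twists in its exit and side turn $Z$ into any $(-t)^k$ and preserve $Y$. A
cell of depth one is an ordinary gate, of either sign, formed from two such
cells. Thus $v_1=\alpha v_0^2$. A cell of depth $h+1$ is an ordinary gate formed
from two cells of depth $h$, with $Y=v_h$ and $Y=-v_h$, which are given the same
dressing. Thus $v_{h+1}=\alpha\Delta^2v_h^2$. No $v_h$ lies in $\p$.

Let $A_h$ be the set of all $(Z-1)/v_h$ for cells of depth $h$. By $(*)$, each
of its elements occurs with both signs of $Y$. Put $B_h=A_h-A_h$. Because the
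two inputs of a gate have opposite $Y$, the summands $1$ in their $Z$ cancel in
$(*)$. We obtain
$$A_1=\frac\gamma\alpha+\Big\{\frac{(-t)^k+(-t)^l}{qv_0}\Big\}_{k,l\in\Z},
\qquad A_{h+1}=-\frac\gamma\alpha+\bigcup_i\mu_iB_h .$$
Put $\theta=qv_0/(1+t)\in\delta\Lambda$. The sets $\theta B_h$ satisfy the
assumptions of lemma~1. So every finite subset of $\delta^{-1}\Lambda$ is
contained in some $B_h$.

Let $\bar\alpha,\alpha^*,\bar\gamma$ be the constants of the final gate. Choose
$h$ such that $B_h$ contains both elements
$x=(\bar\gamma\pm(Q-2)\bar\alpha)/\delta$. Form the final gate from two cells
of depth $h$ with $Y_1=v_h=-Y_2$ and $Z_2-Z_1=xv_h$. For either sign, $(*)$
gives
$$Z+(Q-2)Y=1,\qquad Y^*=\mp\lambda,\qquad\text{where }
\lambda=\alpha^*v_h^2\notin\p .$$

Given a piece $y$, attach it to the entrance of this cell. Join its other end
and the side of the cell to a disc, from which one further band leaves. The
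result is a piece of value
$$y\,\big(Z+(Q-2)Y\big)+Y^*=y\mp\lambda .$$
Cutting the segment $P_2$ of the final gate gives back the old piece and a split
trivial knot. So (6) applies, with root $P_2$ and with both signs. Using it
repeatedly, we get $\A+\lambda\Lambda\subset\A$.

\medskip
The fourth step deals with roots of unity. Let $I$ be the ideal generated by
the elements $\lambda$, for all $\p$ as above, and put
$\bar\Lambda=\Lambda/I$. Then $\A+I\subset\A$. Each minimal prime over $I$ is
either maximal, or generated by a cyclotomic polynomial other than $t^2+t+1$.
Choose a new number $N$, divisible by $12$ and by the orders of these
cyclotomic polynomials, such that $R^{2N}\equiv1$ modulo each of these maximal
ideals. This is possible because their residue fields are finite. By (4), the
element
$$\varepsilon=\kappa c_N(Q-2)$$
lies in every minimal prime over $I$. So it is nilpotent in $\bar\Lambda$. Put
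$\nu=(t^2-1)\varepsilon$.

Applying $L_N$ to $t^{\pm2}$ exactly $j$ times gives the value
$1+(t^{\pm2}-1)\varepsilon^j$. The outermost lasso is a root in the sense
of~(6). By (6) and (5), for each $f\in\Lambda$ the set $\A$ contains an element
congruent to
$$1+f(t^2-1)\varepsilon^j\quad\text{modulo }(t^2-1)\varepsilon^{j+1}.$$
Correcting one power of $\varepsilon$ after the other, we see that the image of
$\A$ in $\bar\Lambda$ contains the group $1+\nu\bar\Lambda$.

We need the orders of vanishing of $\nu$. Near an $N$-th root of unity of order
at least five, (3) and (4) give
$$c_N=-\frac{2Q(2Q-5)}{(Q-1)(Q-2)}\,(t^N-1)+O\big((t^N-1)^2\big).$$
The zero is simple, since $5/2$ is not an algebraic integer. Also
$c_N(\pm i)\neq0$. So $\nu$ has a double zero at the roots of order $6$, and a
simple zero at all other $N$-th roots of order at least four.

Let $C_0$ be the positive trefoil. Let $C_{j+1}$ bound a punctured torus, with
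one band tied into $C_j$ with framing zero, and with $N_j$ positive twists in
the other. Here $N_j$ is a large multiple of $N$. Every $C_j$ has a Legendrian
representative with $tb=1$. Indeed, stabilize $C_j$ to $tb=0$; then $C_{j+1}$
arises from the standard trivial knot by two surgeries. We claim that, for
large $j$, the polynomial $J_{C_j}-1$ vanishes at least to the same order as
$\nu$ at every $N$-th root of unity other than $\omega^{\pm1}$.

For $t=\pm1$ we follow X.-S.~Lin (\cite{Li}). The knot $C_j$ has a diagram with
$j+1$ disjoint sets of crossings, such that changing any non-empty union of
them unknots it. To pass from $j$ to $j+1$, double each set, and add to it
crossing changes that restore the framing. The new set untwists the second band.
By (1) and (3), the difference of two crossings, corrected for framing, is
divisible by $t^2-1$. The alternating sum over all unions shows that
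$J_{C_j}-1$ is divisible by $(t^2-1)^{j+1}$.

For the other roots, expand both bands in the projectors of (3). The knot
becomes trivial when either band is made standard. Hence
$$J_{C_{j+1}}-1=\sum_{k,l\in\{1,2\}}e_{kl}\,(x_k-1)\big(t^{l(l+1)N_j}-1\big).$$
Here $x_k$ is the normalized coloured Jones polynomial of $C_j$ of dimension
$2k+1$, and the $e_{kl}$ have poles only where $Q=1$ or $Q=2$. This gives a
zero at every $N$-th root of order at least five. By the symmetry principle of
R.~Kirby and P.~Melvin (\cite{KM}), the normalized coloured Jones polynomial of
dimension $d-1$ of any knot equals $1$ at roots of order $d$. This settles the
order $4$. At roots of order $6$ it gives $x_2=1$, and we have just seen that
$x_1=1$ there if $j\geqslant1$. So the zero is at least double, and the claim
follows.

Put $J=J_{C_j}$ for a large $j$. We also have $J\equiv1$ modulo the maximal
ideals considered above, since the twists of the second band are invisible
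there. So $J-1$ is nilpotent in $\bar\Lambda$. By the claim, it is annihilated
by a positive integer in $\bar\Lambda/\nu\bar\Lambda$. The binomial theorem now
gives $J^m\in1+\nu\bar\Lambda$ for some $m\geqslant1$. Hence $\A$ contains an
element congruent to $J^{-m}$ modulo $I$. By (5) it contains $t^{-4m}J^m$. It
therefore contains an element of $t^{-4m}+I$, and so $t^{-4m}$ itself.
Multiplying by a power of $t^2$, we conclude that $t^{-2}\in\A$.
\end{proof}

\begin{remarks}\quad
\begin{enumerate}
\item The proof applies to any connected Seifert surface of an oriented link.
So every link has the Jones polynomial of a fillable link.

\item The knots $\widetilde K$ for different $g$ are pairwise non-concordant.
Thus the Jones polynomial of any knot occurs in infinitely many smooth
concordance classes of quasipositive knots.

\item Our fillings use births, so they come from ribbon surfaces rather than
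Seifert surfaces. We do not know whether $\widetilde K$ can be chosen strongly
quasipositive. The depth provided by lemma~1 is very large, and we have not
tried to find small examples.
\end{enumerate}
\end{remarks}

\end{document}
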